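\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{mainrem}[mainthm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lp}{\mathfrak p}
\newcommand{\Ln}{\mathfrak n}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\G}{\mathsf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Invariant curvature conditions]{Ricci flow invariant curvature conditions without Ad-invariance}
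\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wilking proved that the Ricci flow ODE preserves a bound $R(v,\bar v)\ge h$ if $h$ is constant and $v$ ranges over a union of complex adjoint orbits. We extend this to arbitrary sets and functions under a linear hypothesis, invariance under certain Gaussian means. For hermitian operators and bounds $h\le 0$ invariant under the compact group, the hypothesis is also necessary. It covers all plurisubharmonic bounds and yields an invariant cone strictly between nonnegative complex sectional curvature and nonnegative sectional curvature. We also determine how weak an invariant condition can be. In every dimension $n\ge4$, a convex condition which contains the nonnegative curvature operators and is preserved by the Ricci flow on $\Sph^n$ either implies nonnegative isotropic curvature or is a lower scalar curvature bound.
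\end{abstract}

\maketitle

Let $\Lg$ be a real Lie algebra with an invariant scalar product, for instance $\so(n)=\Lambda^2\R^n$ or $\mathfrak u(n)$. We extend $\ml\cdot,\cdot\mr$ complex bilinearly to $\Lg_\C=\Lg\otimes_\R\C$ and put $|v|^2=\ml v,\bar v\mr$. The connected adjoint groups are denoted by $\G\subset\G_\C$. We call $v$ nilpotent if $v\in[\Lg_\C,\Lg_\C]$ and $\ad_v$ is nilpotent.

Let $\cH$ be the space of hermitian endomorphisms of $\Lg_\C$, with identity $I$. We identify $R\in\cH$ with the form $R(v):=\ml Rv,\bar v\mr$. The Ricci flow ODE is
\begin{equation}\label{ode}
R'=Q(R):=R^2+R^\#,\qquad R^\#(v)=\tfrac12(R\otimes R)(\delta_v),
\end{equation}
where $\delta_v=\sum_a b_a\otimes[b_a,v]$ for an orthonormal basis $b_a$ of $\Lg$. On the invariant subspace $S^2(\Lg)$ of real operators this is the usual equation. The algebraic curvature operators $S^2_B(\so(n))$ and the K\"ahler curvature operators form invariant subspaces too. For any set $S\subset\Lg_\C$ and any function $h\colon S\to[-\infty,\infty)$ put
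\[
C(S,h):=\{R\in\cH\mid R(v)\ge h(v)\text{ for all }v\in S\}.
\]

Wilking [2013, Theorem 1] showed that $C(S,h)\cap S^2(\Lg)$ is invariant under \eqref{ode} if $S$ is $\Ad_{\G_\C}$-invariant and $h$ is constant. Ustinovskiy [2021] carried the argument over to hermitian operators and to a class of $\Ad_{\G_\C}$-invariant functions $h$. In both cases the group $\G_\C$ maps $C(S,h)$ into itself. What matters, however, is only that it does so on average. For $x\in\Lg_\C$ we define the \emph{Gaussian mean} $M_x\colon\cH\to\cH$ by
\[
(M_xR)(v):=\frac1\pi\int_\C R\bigl(e^{\zeta\ad_x}v\bigr)\,e^{-|\zeta|^2}\,d^2\zeta
=\sum_{k=0}^\infty\frac{R(\ad_x^kv)}{k!}.
\]

\begin{mainthm}\label{thm: main}
Let $S\subset\Lg_\C$ and $h\colon S\to[-\infty,\infty)$.
\begin{enumerate}
\item[a)] If every $M_x$ maps $C(S,h)$ into itself, then $C(S,h)$ is invariant under \eqref{ode}.
\item[b)] The converse holds if $S$ and $h$ are $\Ad_\G$-invariant and $h\le0$.
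\item[c)] If $S$ is an $\Ad_\G$-invariant set of nilpotent elements, then $C(S,0)$ is invariant under \eqref{ode} if and only if the closure of $\C\cdot S$ is $\Ad_{\G_\C}$-invariant.
\end{enumerate}
\end{mainthm}

Invariance under the compact group $\G$ is needed anyway for a set to define a curvature condition. Part c) says that on nilpotent elements Wilking's hypothesis is the right one. In general it is much stronger than necessary.

\begin{maincor}\label{cor: psh}
If $S$ is $\Ad_{\G_\C}$-invariant and $h$ is plurisubharmonic on each orbit in $S$, then $C(S,h)$ is invariant under \eqref{ode}.
\end{maincor}

No growth condition and no continuity across orbits is required. By Hamilton's maximum principle [1986], a closed convex $\Or(n)$-invariant subset of $S^2_B(\so(n))$ which is invariant under \eqref{ode} is preserved by the Ricci flow on compact manifolds.

\begin{mainrem}\label{rem: ex}
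Here are some examples. The last two are verified in section~\ref{sec: ex}.
\begin{enumerate}
\item[a)] Functions which are constant on orbits give back Wilking's theorem. One may add to them any nonnegative hermitian form, or $|F|^p$ or $\log|F|$ for a holomorphic map $F\colon\Lg_\C\to\C^k$ and $p>0$.
\item[b)] The cone $C(S,0)$ is invariant for \emph{every} set $S$ containing the quadric $\ml v,v\mr=0$. In particular the Ricci flow preserves nonnegative sectional curvature on compact manifolds with $2$-nonnegative curvature operator. For $n\ge4$ this combined condition is not one of Wilking's cones.
\item[c)] Consider the operators $R\in S^2_B(\so(n))$ such that
\[
R(v)\ge P(v)-c\,|\ml v,v\mr|\quad\text{for all $v\in\so(n,\C)$ of rank $2$}
\]
for some $c\ge0$ and some nonnegative curvature operator $P$ with sectional curvatures $\ge c$. Their closure $K$ is an invariant convex cone on which the sectional curvature is nonnegative. For $n\ge4$ it strictly contains the cone of nonnegative complex sectional curvature, which is the largest of Wilking's cones with this property. The inequality with $P=0$ and $c=1$ was used by Brendle [2008].
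\end{enumerate}
\end{mainrem}

Having enlarged the list, one would like to know whether some other method could produce substantially weaker conditions. For $h\le0$ the sets $C(S,h)$ are convex and contain all nonnegative operators, and from now on we retain only these properties. Call $C\subset S^2_B(\so(n))$ \emph{admissible} if it is closed, convex, $\Or(n)$-invariant and contains all nonnegative curvature operators. It need not be a cone. Richard [2014] pointed out that a condition might conceivably be preserved by the flow without being invariant under the ODE. For admissible sets this does not happen.

\begin{mainthm}\label{thm: pde}
Let $n\ge3$ and let $C$ be an admissible set which is not invariant under \eqref{ode}. Then $\Sph^n$ has a metric with curvature in the interior of $C$ whose Ricci flow leaves $C$.
\end{mainthm}

\begin{mainthm}\label{thm: pic}
Let $n\ge4$ and let $C$ be an admissible set which is preserved by the Ricci flow on $\Sph^n$. Then either all operators in $C$ have nonnegative isotropic curvature, or $C=\{R\mid\scal(R)\ge h\}$ for some $h\in[-\infty,0]$.
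\end{mainthm}

Nonnegative isotropic curvature is itself preserved, by Brendle and Schoen [2009] and Nguyen [2010], so the theorem is sharp. Gururaja, Maity and Seshadri [2013] obtained the first alternative for Wilking's cones in dimensions $n\ge5$. Richard and Seshadri [2016] proved the dichotomy in dimension four, for all ODE-invariant curvature cones with $I$ in their interior. In [2015] they showed in every dimension $n\ge4$ that the only proper cone of this kind containing the Weyl operators is $\{\scal\ge0\}$.

Brendle and Tsiamis [2026] recently completed the classification of compact manifolds with positive isotropic curvature and without nontrivial incompressible $(n-1)$-dimensional space forms. By Theorem~\ref{thm: pic}, their curvature hypothesis covers the interior of every preserved admissible set other than a scalar curvature bound.

As another consequence, \emph{neither positive sectional curvature nor positive Ricci curvature is preserved on $\Sph^n$ for any $n\ge4$}. Indeed, scale $\C P^2$ to have sectional curvature in $[1,4]$, subtract $I$ from its curvature operator and extend the result by zero to $\so(n)$. This operator has nonnegative sectional curvature and a negative isotropic curvature, so Theorems~\ref{thm: pde} and~\ref{thm: pic} apply. For earlier examples of this type see B\"ohm and Wilking [2007], M\'aximo [2011], Bettiol and Krishnan [2023], who treat $\Sph^4$, and Gonz\'alez-\'Alvaro and Zarei [2025].

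Theorem~\ref{thm: main}~b) has two limitations. It concerns hermitian operators, and we show in subsection~\ref{subsec: real} that its analogue for real operators is false. We do not know whether the assumption $h\le0$ can be dropped.

Sections~\ref{sec: suff} and~\ref{sec: nec} contain the two directions of Theorem~\ref{thm: main}, and section~\ref{sec: ex} the examples. The remaining sections, on Theorems~\ref{thm: pde} and~\ref{thm: pic}, can be read independently of the first three.

\section{Proof of Theorem~\ref{thm: main} a)}\label{sec: suff}

We may assume that $C=C(S,h)$ is nonempty. Put
\[
\phi(v):=\inf_{R\in C}R(v)\in[-\infty,\infty),\qquad v\in\Lg_\C.
\]
This function is upper semicontinuous, and $\phi(cv)=|c|^2\phi(v)$ for $c\in\C^*$. Since $\phi\ge h$ on $S$, we have $C=\{R\in\cH\mid R\ge\phi\}$. Thus we can work on the compact unit sphere, whatever $S$ and $h$ look like at infinity. We call $(R,v)$ a \emph{contact pair} if $R\in C$, $|v|=1$ and $R(v)=\phi(v)$. The first lemma is the usual barrier argument.

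\begin{lem}\label{lem: barrier}
Let $X$ be a locally Lipschitz vector field on $\cH$ with $X(R)(v)\ge0$ for all contact pairs. Then $C$ is invariant under $R'=X(R)$.
\end{lem}

\begin{proof}
Let $R(t)$, $t\in[0,T]$, be a solution with $R(0)\in C$, and put $R_\eps(t)=R(t)+\eps e^{Lt}I$. Fix $L$ so large that $R_\eps'-X(R_\eps)$ is positive definite on $[0,T]$ for all small $\eps>0$. The set of $(t,v)$ with $|v|=1$ and $R_\eps(t)(v)\le\phi(v)$ is compact and contains no point with $t=0$. If it is nonempty, choose a point $(t_0,v)$ in it with $t_0$ minimal. Then $R_\eps(t)\in C$ for $t<t_0$ and hence for $t=t_0$. So $(R_\eps(t_0),v)$ is a contact pair and
\[
0\ge R_\eps'(t_0)(v)>X(R_\eps(t_0))(v)\ge0,
\]
which is absurd. Therefore $R_\eps(t)\in C$ on $[0,T]$, and we let $\eps\to0$.
\end{proof}

\begin{lem}\label{lem: levi}
All $M_x$ map $C$ into itself if and only if
\begin{equation}\label{levi}
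R([x,v])\ge0\quad\text{for all contact pairs $(R,v)$ and all $x\in\Lg_\C$.}
\end{equation}
\end{lem}

\begin{proof}
For real $s$ we have
\begin{equation}\label{taylor}
(M_{sx}R)(v)=R(v)+s^2R([x,v])+O(s^4).
\end{equation}
If $M_{sx}R\in C$, the left side is at least $\phi(v)$, and \eqref{levi} follows. Conversely, $M_x$ is the time one map of the linear vector field $X(R)=R([x,\cdot\,])$. If \eqref{levi} holds, Lemma~\ref{lem: barrier} applies to this field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main} a)]
Let $(R,v)$ be a contact pair. By \eqref{levi}, $R$ is nonnegative on $T=[\Lg_\C,v]$. It is Wilking's observation that this forces $R^\#(v)\ge0$. In our notation, the tensor $\delta_v\in\Lg_\C\otimes T$ is skew symmetric, so it lies in $T\otimes T$, where $R\otimes R$ is nonnegative. As $R^2(v)=|Rv|^2\ge0$, Lemma~\ref{lem: barrier} applies to $Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: psh}]
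Let $R\in C$ and $v\in S$. The function $\zeta\mapsto R(e^{\zeta\ad_x}v)$ dominates the subharmonic function $\zeta\mapsto h(e^{\zeta\ad_x}v)$. Its mean over each circle $|\zeta|=r$ is therefore at least $h(v)$. Hence $M_xR\in C$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main} b) and c)}\label{sec: nec}

We assume now that $C=C(S,h)$ is invariant under \eqref{ode}, that $S$ and $h$ are $\Ad_\G$-invariant and that $h\le0$. Then $\phi$ is $\Ad_\G$-invariant, and $\phi\le0$ because $0\in C$. The Gaussian means appear when \eqref{ode} is linearized at an operator of rank one.

\begin{lem}\label{lem: linear}
If $R\in C$ and $\ml x,v\mr=0$, then $(M_xR)(v)\ge\phi(v)$.
\end{lem}

\begin{proof}
We normalize $|x|=1$ and prove the inequality for all $M_{sx}$, $s\ge0$. The form $\xi(u)=|\ml u,x\mr|^2$ is an orthogonal projection. Its kernel $x^\perp=\{u\mid\ml u,x\mr=0\}$ contains the image of $\ad_x$. For $E\in\cH$ we have
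\[
(\xi\otimes E)(\delta_u)=(E\otimes\xi)(\delta_u)=E([x,u]).
\]
In particular $\xi^\#=0$, and $\xi/(1-t)$ solves \eqref{ode}.

Let $R_\eps(t)$ be the solution with initial value $\xi+\eps R$, $\eps>0$. We have $R+\xi/\eps\in C$, and $\eps C$ is invariant since $Q$ is homogeneous. Thus $R_\eps(t)\in\eps C$. For fixed $t\in[0,1)$,
\[
R_\eps(t)=\tfrac{\xi}{1-t}+\eps E(t)+O(\eps^2),
\]
where $E(0)=R$ and
\[
(1-t)E'=\xi E+E\xi+E([x,\cdot\,]).
\]
Since $\xi(v)=0$, it follows that $E(t)(v)\ge\phi(v)$. The form $\xi E+E\xi$ vanishes on $x^\perp$. Hence the restriction of $E$ to $x^\perp$ solves $(1-t)E'=E([x,\cdot\,])$, and it agrees there with $M_{sx}R$ for $s^2=-\log(1-t)$.
\end{proof}

The restriction $\ml x,v\mr=0$ will matter only for nilpotent $v$. We deal with these by a nearest point argument in the spirit of Bony [1969].

\begin{lem}\label{lem: nil}
Let $N$ be the set of nilpotent $v$ with $\phi(v)>-\infty$. Then $\phi=0$ on $N$, and $N$ is $\Ad_{\G_\C}$-invariant.
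\end{lem}

\begin{proof}
Let $0\ne v\in N$. By the Jacobson--Morozov theorem, $v$ is part of an $\mathfrak{sl}_2$-triple whose semisimple element $y$ satisfies $[y,v]=2v$. Let $\Lp$ and $\Ln$ be the sums of the eigenspaces of $\ad_y$ with eigenvalues $\ge0$ and $\ge2$, respectively. Then $\Lp$ is a parabolic subalgebra, $\Ln$ consists of nilpotent elements, and
\[
\ml\Lp,\Ln\mr=0,\qquad [\Lp,\Ln]=[\Lp,v]=\Ln,
\]
see [Collingwood and McGovern, 1993]. Lemma~\ref{lem: linear} gives $e^{4s^2}R(v)=(M_{sy}R)(v)\ge\phi(v)$ for all $s$ and all $R\in C$. So $R(v)\ge0$. This shows that $\phi=0$ on $N$, and in particular that $N$ is closed.

Let $\mathsf P\subset\G_\C$ be the connected subgroup with Lie algebra $\Lp$. The orbit $\Omega=\Ad_{\mathsf P}v$ is a connected open $\C^*$-invariant subset of $\Ln$. The Iwasawa decomposition gives $\G_\C=\G\cdot\mathsf P$, so it remains to prove the following.

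\smallskip\noindent{\bf Claim.} $\Omega\subset N$.\smallskip

Otherwise $N\cap\Omega$ has a boundary point of norm one in $\Omega$. Choose a unit vector $w\in\Omega\setminus N$ so close to it that a unit vector $u\in N\cap\Ln$ nearest to $w$ lies in $\Omega$. Since $N$ is $\C^*$-invariant, $u$ maximizes $|\ml\cdot,\bar w\mr|$ among the unit vectors of $N\cap\Ln$, and the maximum $c$ is less than $1$. The form
\[
R_0(z)=c^2|z|^2-|\ml z,\bar w\mr|^2
\]
vanishes at $u$ and is nonnegative on $N\cap\Ln$. Thus $R_0\ge\phi$ on $\Ln$.

Let $\Pi\in\cH$ be the squared distance to $\Ln$, and let $\eps>0$. By semicontinuity $R_0+\eps I>\phi$ near the unit sphere of $\Ln$. Hence $R_0+\eps I+L\Pi\in C$ for large $L$. We apply Lemma~\ref{lem: linear} to this form, to $u$ and to $x\in\Lp$. The term $L\Pi$ does not contribute because $\ad_x^ku\in\Ln$. Letting $\eps\to0$ we obtain $(M_xR_0)(u)\ge0$ for all $x\in\Lp$. By \eqref{taylor}, $R_0$ is nonnegative on $[\Lp,u]=\Ln$. But $R_0(w)=c^2-1<0$, a contradiction.
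\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main} b)]
We verify \eqref{levi} for a contact pair $(R,v)$. If $v$ is nilpotent, then $v\in N$. By Lemma~\ref{lem: nil}, $R$ vanishes at $v$ and is nonnegative on its $\G_\C$-orbit. So $(M_{sx}R)(v)\ge R(v)$, and \eqref{taylor} gives the result.

If $v$ is not nilpotent, then $v\notin[\Lg_\C,v]$, since a relation $[y,v]=v$ makes $\ad_v$ shift the generalized eigenspaces of $\ad_y$. The space $[\Lg_\C,v]$ is the orthogonal complement of the centralizer of $v$ with respect to $\ml\cdot,\cdot\mr$. Hence there is a $z$ with $[z,v]=0$ and $\ml z,v\mr\neq0$. Adding a multiple of $z$ to $x$ we can arrange $\ml x,v\mr=0$ without changing $[x,v]$. Now Lemma~\ref{lem: linear} and \eqref{taylor} show $R([x,v])\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main} c)]
We may assume $S\neq\emptyset$ and replace $S$ by the closure of $\C\cdot S$. One direction follows from a). For the other, let $w\notin S$ be a unit vector. For $c<1$ close to $1$, the cone $C(S,0)$ contains $c^2I-|\ml\cdot,\bar w\mr|^2$. Thus $\phi(w)=-\infty$. Consequently $S=N$, and Lemma~\ref{lem: nil} applies.
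\end{proof}

\subsection{A negative result for real operators}\label{subsec: real}
Write $\Lg=\so(4)=\Lambda^+\oplus\Lambda^-$ and let $A_\pm$ be the diagonal blocks of $R\in S^2(\Lg)$. Let $D$ be the cone on which both blocks are $2$-nonnegative and
\[
\lambda_{\min}(A_+)+\lambda_{\min}(A_-)\ge0.
\]
Then $D=C(S,0)\cap S^2(\Lg)$, where $S$ consists of the nilpotent elements of the ideals $\Lambda^\pm_\C$ and of all $u_++iu_-$ with real unit vectors $u_\pm\in\Lambda^\pm$. If $A_\pm$ is $2$-nonnegative, then $\lambda_{\min}(A_\pm)$ is the infimum of $R$ on the orbit $\{v\in\Lambda_\C^\pm\mid\ml v,v\mr=1\}$. It is therefore nondecreasing under \eqref{ode}, and $D$ is invariant.

Nevertheless $D$ is not of the form $C(S',h')\cap S^2(\Lg)$ for any set $C(S',h')$ preserved by the Gaussian means. Suppose it were. Consider $R\in D$ with $A_+=\mathrm{diag}(-1,2,4)$, $A_-=\mathrm{diag}(1,2,2)$ and an arbitrary off-diagonal block. Let $u_\pm$ be the first basis vectors. Since $R-\eps I\notin D$ for all $\eps>0$, there is a contact pair $(R,v)$ for $C(S',h')$. The boundary of $D$ is smooth at $R$, so the functional $E\mapsto E(v)$ on $S^2(\Lg)$ is a multiple of $E\mapsto E(u_+)+E(u_-)$. This means $v\in\C\cdot(u_+\pm iu_-)$. By \eqref{levi}, $R$ is nonnegative on $\{u_+,u_-\}^\perp$, which is false for a suitable off-diagonal block.

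\section{Some new invariant conditions}\label{sec: ex}

We begin with Remark~\ref{rem: ex}~b). Let $S$ contain the quadric $\ml v,v\mr=0$, and let $(R,v)$ be a contact pair for the cone $C(S,0)$. Then $R(v)=0$. If $\ml v,v\mr=0$, then $R\ge0$ on the orbit of $v$, and \eqref{levi} follows from \eqref{taylor}. Otherwise let $u\in v^\perp$ with $\ml u,u\mr=-\ml v,v\mr$. Both $v+u$ and $v-u$ lie on the quadric, so
\[
2R(u)=R(v+u)+R(v-u)\ge0.
\]
The multiples of such $u$ are dense in $v^\perp\supset[\Lg_\C,v]$. Thus \eqref{levi} holds again, and $C(S,0)$ is invariant.

The set $K$ of Remark~\ref{rem: ex}~c) is an $\Or(n)$-invariant convex cone, since the pairs $(P,c)$ form one. Each function $P(v)-c|\ml v,v\mr|$ is plurisubharmonic on orbits. By Corollary~\ref{cor: psh}, $K$ is the closure of a union of invariant sets and hence invariant. For real $v$ of rank $2$ the bound is nonnegative. The choice $P=0$, $c=0$ gives nonnegative complex sectional curvature. The remaining assertions of b) and c) follow from two claims.

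\smallskip\noindent{\bf Claim 1.} Let $S$ be $\Ad_{\SO(n,\C)}$-invariant. If all operators in $C(S,0)\cap S^2_B(\so(n))$ have nonnegative sectional curvature, then they have nonnegative complex sectional curvature.\smallskip

We may assume that $S$ is closed and $\C^*$-invariant. Write $e_{ij}=e_i\wedge e_j$. For $\eps>0$ the curvature operator $(1-\eps)I-e_{12}\otimes e_{12}$ is not in $C(S,0)$. Letting $\eps\to0$ we see that $e_{12}\in S$. The multiples of the orbit of $e_{12}$ are dense in the set of rank $2$ elements, and the claim follows.

\smallskip\noindent{\bf Claim 2.} For $n\ge4$ there is a $2$-positive $R\in K$ with a negative complex sectional curvature.\smallskip

Put
\[
v_0=(2e_1+ie_2)\wedge(2e_3+ie_4)=a+ib,\qquad a=4e_{13}-e_{24},\quad b=2(e_{14}+e_{23}).
\]
We have $a\wedge a=b\wedge b\ne0$ and $a\wedge b=0$. So the only rank $2$ elements of $\C a+\C b$ are the multiples of $v_0$ and $\bar v_0$. None of them is real, and $\ml v_0,v_0\mr=9$. The space $\{a,b\}^\perp$ is spanned by the real rank $2$ elements
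\[
e_{12},\quad e_{34},\quad e_{13}+4e_{24}+2(e_{12}+e_{34}),\quad e_{14}-e_{23}+e_{12}+e_{34},
\]
together with the $e_{ij}$ with $i<j$ and $j\ge5$. Let $P$ be the sum of $x\otimes x$ over these elements. It is a nonnegative curvature operator with kernel $\C a+\C b$. Its sectional curvatures are therefore at least some $c>0$. Moreover $P(v)+c|\ml v,v\mr|$ is positive on the compact set of unit elements of rank $2$. It follows that $2P$ is an interior point of $K$.

Now let $E=I-2e_{13}\otimes e_{13}$ and $R=2P+\eps E$. On $\R a+\R b$ the form $E$ has eigenvalues $-\tfrac{15}{17}$ and $1$. Hence $R$ is $2$-positive and lies in $K$ for small $\eps>0$, whereas $R(v_0)=-7\eps$.

\section{A converse of the maximum principle}\label{sec: pde}

We prove Theorem~\ref{thm: pde} by constructing a germ of a metric and then closing it up to a sphere. For selfadjoint $A,B$ on $\R^n$ we write $(A\wedge B)(x\wedge y)=\frac12(Ax\wedge By+Bx\wedge Ay)$. Since $C$ is closed and convex, adding a nonnegative curvature operator to an element of $C$ gives an element of $C$. Adding a positive one gives an interior point.

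\begin{lem}\label{lem: ball}
There are $R_*\in\partial C$, a unit vector $A\in S^2_B(\so(n))$ and $d>0$ such that $\ml A,Q(R_*)\mr<0$ and
\[
\{R\mid |R-R_*|^2\le2d\ml A,R-R_*\mr\}\subset C\subset\{R\mid\ml A,R-R_*\mr\ge0\}.
\]
\end{lem}

\begin{proof}
The interior of $C$ is dense in $C$. Hence some solution $R(t)$ of \eqref{ode} starts in the interior and reaches $\partial C$ at a first time $t_1$. For $t<t_1$ let $R_*$ be a boundary point nearest to $R(t)$, let $d=d(t)$ be its distance, and put $A=(R(t)-R_*)/d$. The ball of radius $d$ about $R(t)$ lies in $C$, and a supporting hyperplane at $R_*$ is tangent to it. This gives both inclusions.

The distance from $R\in C$ to $\partial C$ is at most $\ml A,R-R_*\mr$, with equality at $R(t)$. So wherever the Lipschitz function $d$ is differentiable,
\[
d'=\ml A,Q(R(t))\mr\ge\ml A,Q(R_*)\mr-Ld,
\]
with $L$ independent of $t$. As $d(t_1)=0$, the term $\ml A,Q(R_*)\mr$ must be negative for some $t$.
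\end{proof}

\begin{lem}\label{lem: germ}
For each $\eps>0$ there is a metric $g=\delta+O(|x|^2)$ near $0\in\R^n$ which satisfies $C$, and for which $R=R_*$ and $\ml A,\Delta R\mr=2n\eps$ at $0$.
\end{lem}

\begin{proof}
Consider
\[
g_{ij}=\delta_{ij}-\tfrac13\ml R_*(e_i\wedge x),e_j\wedge x\mr+k_{ij}(x),
\]
where $k$ is homogeneous of degree four. Let $R(x)$ be the curvature operator at $\exp_0(x)$ in a radially parallel orthonormal frame. Since $-\id$ is an isometry, $R(x)=R_*+q(x)+O(|x|^4)$ with $q$ quadratic. Adding $\ml\xi,x\mr^4\,b$ to $k$, for $\xi\in\R^n$ and a symmetric matrix $b$, changes $q$ by the linearized curvature
\[
-12\,\ml\xi,x\mr^2\,(\xi\otimes\xi)\wedge b.
\]
The curvature operator $A\ne0$ has a nonzero sectional curvature. Thus for a suitable $b=\eta\otimes\eta$, the number $\ml A,(\xi\otimes\xi)\wedge b\mr=\frac12A(\xi\wedge\eta)$ is nonzero on a nonempty open set of vectors $\xi$. The corresponding squares $\ml\xi,x\mr^2$ span all quadratic forms. We can therefore choose $k$ with $\ml A,q(x)\mr=\eps|x|^2$.

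Then $\ml A,\Delta R\mr=2n\eps$ at $0$. Since $|R(x)-R_*|^2=O(|x|^4)$, the first inclusion of Lemma~\ref{lem: ball} shows that $R(x)\in C$ for small $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: pde}]
Choose $\eps>0$ with $n\eps+\ml A,Q(R_*)\mr<0$ and take $g$ from Lemma~\ref{lem: germ}. In corresponding orthonormal frames, the curvature operator of a conformal metric $\varphi^{-2}g$ is
\begin{equation}\label{conf}
\varphi^2R_g+2\varphi\,\Hess_g(\varphi)\wedge\id-|d\varphi|_g^2\,I.
\end{equation}
For large $\lambda$ put $r=\lambda|x|$ and $\varphi=(1+r^6)^{1/3}$. The metric $\varphi^{-2}\delta$ is invariant under the inversion $r\mapsto1/r$, so it extends smoothly to $\Sph^n=\R^n\cup\{\infty\}$. By \eqref{conf} its curvature operator has the eigenvalues $4\lambda^2r^4\varphi^{-4}$ and $12\lambda^2r^4\varphi^{-4}$. It is thus positive except at $0$ and $\infty$, where it vanishes.

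Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
g_\lambda=\delta+\chi(r)(g-\delta),\qquad\tilde g=\varphi^{-2}g_\lambda.
\]
On $\{r\le2\}$ we have, uniformly in $\lambda$,
\[
\partial^j(g_\lambda-\delta)=O(|x|^{2-j}),\qquad\partial^j(\varphi-1)=O(\lambda^jr^{6-j}),\qquad j=0,1,2.
\]
Hence $R_{g_\lambda}$ is bounded. Comparing \eqref{conf} for $g_\lambda$ and for $\delta$ gives
\[
R_{\tilde g}\ge R_{g_\lambda}+(c_1\lambda^2r^4-c_2r^6)I\quad\text{on }\{r\le2\},
\]
with $c_1,c_2>0$ independent of $\lambda$. For large $\lambda$ we conclude that $R_{\tilde g}>R_g$ on $\{0<r\le1\}$ and $R_{\tilde g}>0$ on $\{1\le r<\infty\}$. So $\tilde g$ satisfies $C$, and it does so strictly away from $0$ and $\infty$.

Since $\tilde g-g=O(|x|^6)$, the values of $R$ and $\Delta R$ at $0$ have not changed. In moving frames the Ricci flow of $\tilde g$ satisfies $\partial_tR=\Delta R+2Q(R)$. At the point $0$ and time $0$ we get
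\[
\partial_t\ml A,R-R_*\mr=2n\eps+2\ml A,Q(R_*)\mr<0.
\]
Thus the flow leaves $C$.

Finally let $f$ be a smooth function which near $0$ and $\infty$ is the squared distance to these points. For small $s>0$, passing from $\tilde g$ to $(1+sf)^{-2}\tilde g$ strictly increases the curvature operator on a fixed neighborhood of the two points, by \eqref{conf}. The new metric therefore has curvature in the interior of $C$ everywhere. By continuous dependence on the initial metric, its flow still leaves $C$.
\end{proof}

\section{Proof of Theorem~\ref{thm: pic}}\label{sec: pic}

By Theorem~\ref{thm: pde}, $C$ is invariant under \eqref{ode}. Suppose that some $R\in C$ has a negative isotropic curvature, say $R(v)<0$ for $v=(e_1+ie_2)\wedge(e_3+ie_4)$. The idea is that near the curvature operator of $\Sph^2\times\Sph^2\times\R^{n-4}$ this defect grows faster than the scalar curvature.

\smallskip\noindent{\bf Claim 1.} $C$ contains an unbounded solution of \eqref{ode} with bounded Ricci curvature.\smallskip

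Put $m=n-4$. Let $\Gamma\subset\Or(n)$ be generated by $\SO(2)\times\SO(2)\times\Or(m)$ and the exchange of $(e_1,e_2)$ with $(e_3,e_4)$. This group preserves $\C v$, so after averaging we may assume that $R$ is $\Gamma$-invariant. Under $\Gamma$ the space $\so(n)$ splits into the inequivalent irreducible summands
\[
\R(e_{12}\pm e_{34}),\qquad\pi_\pm,\qquad\R^4\wedge\R^m,\qquad\Lambda^2\R^m,
\]
where $\pi_\pm$ is the orthogonal complement of $e_{12}\pm e_{34}$ in $\Lambda^\pm\subset\so(4)$. Hence $R$ is scalar on each of them. Let $a$, $k$ and $l$ be its eigenvalues on $\pi_+$, $\R^4\wedge\R^m$ and $\Lambda^2\R^m$. Since $v\in\pi_+\otimes\C$, we have $a<0$.

Let $s$ be the trace of $R$ on $\Lambda^+$. By the Bianchi identity it is also the trace on $\Lambda^-$, and $\Ric(R)$ has the eigenvalues $s+mk$ on $\R^4$ and $4k+(m-1)l$ on $\R^m$. In an orthonormal eigenbasis $b_\alpha$ with eigenvalues $r_\alpha$ one has $R^\#(u)=\frac12\sum r_\alpha r_\beta\ml u,[b_\alpha,b_\beta]\mr^2$ for real $u$. So \eqref{ode} gives
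\begin{align*}
a'&=a^2+2a(s-2a)+mk^2,& s'&=s^2+3mk^2,\\
k'&=k\bigl(s+k+(m-1)l\bigr),& l'&=4k^2+(m-1)l^2.
\end{align*}
For $m\le1$ we let a missing eigenvalue solve its equation with initial value $0$. It does not influence the others.

We add $L(e_{12}\otimes e_{12}+e_{34}\otimes e_{34})$ to $R$, with $L$ large. This keeps $R$ in $C$, raises $s$ by $L$ and leaves $a$, $k$, $l$ unchanged. Introduce $y=-a/s$, $\kappa=k/s$, $\mu=l/s$ and a new time $\tau$ with $d\tau=s\,dt$ and $\tau(0)=0$. Then
\begin{align*}
\dot y&=(y-m\kappa^2)(1+3y),&\dot s&=s(1+3m\kappa^2),\\
\dot\kappa&=\kappa\bigl(\kappa+(m-1)\mu-3m\kappa^2\bigr),&\dot\mu&=-\mu+4\kappa^2+(m-1)\mu^2-3m\kappa^2\mu.
\end{align*}
The last three equations do not involve $y$. The quantity $w=\kappa^2+\mu^2$ satisfies $w(0)=O(L^{-2})$, and $\dot w\le c(n)w^{3/2}$ as long as $w\le1$. Thus $w=O(L^{-2})$ on $[0,\sqrt L]$. For fixed large $L$ the functions $s,k,l$ therefore exist and are bounded on this interval.

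On the other hand $y(0)\ge c/L$ for some $c>0$. For large $L$ it follows that $y$ increases and $m\kappa^2\le y/2$, as long as $y$ exists in $[0,\sqrt L]$. Hence
\[
\frac{d}{d\tau}\log\frac{y}{1+3y}\ge\frac12.
\]
Since $\frac y{1+3y}<\frac13$, the function $y$ blows up at a time $\tau\le2\log L+O(1)<\sqrt L$. This proves Claim~1.

\smallskip\noindent{\bf Claim 2.} $C+W=C$ for every Weyl operator $W$.\smallskip

A limit point of $R(t)/|R(t)|$ at the blow up time is a nonzero Weyl operator. It lies in the recession cone $\{E\mid C+\R_+E\subset C\}$, which is closed, convex and $\Or(n)$-invariant. Now a nonzero closed convex invariant cone in a nontrivial irreducible representation of $\Or(n)$ is the whole space. Indeed, every orbit has barycenter $0$, so a linear functional which is nonnegative on a nonzero orbit vanishes identically. The Weyl operators form such a representation, and Claim~2 follows.

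\smallskip
For cones one could now quote Richard and Seshadri [2015]. We finish with an argument that applies to all admissible sets. By Claim~2, $C=\Ric^{-1}(D)$ for a closed convex $\Or(n)$-invariant set $D$ of symmetric matrices. Recall that
\[
\Ric(Q(R))=R*\Ric(R),\qquad (R*\rho)_{ij}=\sum_{p,q}R_{ipjq}\rho_{pq}.
\]
Let $\rho=\Ric(R)\in D$ and let $W$ be a Weyl operator. By invariance, $(R+cW)*\rho$ lies in the tangent cone $T_\rho D$ for all $c\in\R$. Letting $c\to\pm\infty$ we obtain $\pm W*\rho\in T_\rho D$. Hence $D$ is invariant under the linear equation $\rho'=W*\rho$ in both time directions.

The map $\rho\mapsto W*\rho$ is selfadjoint and has traceless image. The matrix $\rho_0=\Ric(e_{12}\otimes e_{12})$ lies in $D$, and $\ml W*\rho_0,\rho_0\mr=2W_{1212}$ is nonzero for a suitable $W$. The solution through $\rho_0$ is then unbounded and has constant trace. So the recession cone of $D$ contains a nonzero traceless matrix, and by irreducibility it contains all of them. Membership in $C$ thus depends only on the scalar curvature. Since $C$ is closed and convex and contains $\R_+I$, it equals $\{\scal\ge h\}$ for some $h\in[-\infty,0]$.\qed

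\end{document}
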